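\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Alt}{Alt}
\newcommand{\FF}{\mathbb F_2}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\Ss}{\mathcal S}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Embedding periodic groups]{Embedding periodic groups in finitely presented periodic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every recursively presented periodic group embeds, with the congruence extension property, in a finitely presented periodic group. As an application, we obtain a single finitely presented periodic group that contains the free Burnside groups $B(m,n)$ of all ranks and all exponents. We also show that no finitely presented periodic group contains all the others. The construction starts from the finitely presented nil algebra recently found by OpenAI.
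\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{periodic} if each of its elements has finite order. The first infinite finitely generated periodic groups were found by Golod \cite{G64}. Novikov and Adian \cite{NA68} then showed that the free Burnside group $B(m,n)$ of rank $m>1$ and large odd exponent $n$ is infinite. By Higman's theorem \cite{H61}, this group, like every recursively presented group, embeds in a finitely presented group. Higman's construction creates free subgroups, and one would like to know how much periodicity the larger group can retain.

For large odd $n$, Ol'shanskii and Sapir \cite{OS02} embedded $B(2,n)$ in a finitely presented extension of a group of exponent $n$ by an infinite cyclic group. Ivanov \cite{I02} gave a shorter construction. Following him, we call $S\le G$ a \emph{$Q$-subgroup} if each normal subgroup of $S$ is the intersection of $S$ with a normal subgroup of $G$. The main theorem of \cite{I02} makes $B(m,n)$, for odd $n>2^{48}$, a $Q$-subgroup both of a finitely presented group $G$ and of $G/G^n$. For odd $n>10^{78}$, it leads to embeddings of $B(2,n)$ in a finitely presented torsion-by-cyclic group and in a weakly finitely presented group of exponent $n$. Later Ol'shanskii \cite{O19} proved Higman's theorem inside the variety of groups of large odd exponent $n$. In all these results the larger group either has elements of infinite order or is given by infinitely many relations.

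An infinite finitely presented periodic group was constructed only in 2026, by OpenAI \cite{OA1}. That group is residually finite \cite{OA2}. Hence, by Zel'manov's solution of the restricted Burnside problem \cite{Z91}, it contains no infinite free Burnside group.

Our main result removes the infinite cyclic quotient from the embeddings of \cite{OS02}, \cite{I02}. It also removes all restrictions on the exponent and on the periodic group to be embedded. Recursive presentations may have countably many generators.

\begin{thm}
Every recursively presented periodic group is a $Q$-subgroup of a finitely presented periodic group. In particular, a finitely generated group embeds in a finitely presented periodic group if and only if it is periodic and recursively presented.
\end{thm}

For groups of finite exponent, one ambient group is enough.

\begin{thm}
There is a finitely presented periodic group that contains, as $Q$-subgroups, all recursively presented groups of finite exponent, in particular the groups $B(m,n)$ for all $m,n\ge1$. This group is not residually finite and has unsolvable word problem.
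\end{thm}

The words ``of finite exponent'' cannot be replaced by ``periodic'' here.

\begin{thm}
No finitely presented periodic group contains copies of all finitely presented periodic groups.
\end{thm}

Our ambient groups have unbounded exponent. We do not decide whether an infinite finitely presented group of finite exponent exists, and we make no assertion about $G/G^n$. The proofs use no small cancellation theory, but they depend on the algebra of the preprint \cite{OA1}, quoted as (I) below.

Several ideas come from earlier work. Deriving infinitely many commutation relations by moving generators towards each other goes back to Baumslag \cite{B72} and Bieri and Strebel \cite{BS80}; for wreath products, compare Cornulier \cite{C06}. Storing data along disjoint paths in non-amenable direct factors is due to Barbieri, Sablik and Salo \cite{BSS}. Lemma 3 is a variant of the argument of Krsti\'c and McCool \cite{KM99}. Lemma 7 combines the wreath product method of B.~Neumann and H.~Neumann \cite{NN59} with a vanishing argument like that of Block and Weinberger \cite{BW92}. Presentations by permutations attached to the edges of a graph were studied in \cite{RTV05}.

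\section{Eight Lemmas}

We write ${}^xy=xyx^{-1}$ and $[x,y]=xyx^{-1}y^{-1}$. A group is \emph{superperfect} if its first two integral homology groups vanish. This class is closed under extensions, free products and restricted direct products. A homomorphism from a superperfect group lifts uniquely through any central extension. If the homomorphism is onto and the extension is perfect, then the lift is onto.

A \emph{subshift} over a group $\Lambda$ is a closed subset of $\mathcal A^\Lambda$, with $\mathcal A$ finite, that is invariant under left shifts. It is \emph{of finite type} if it is defined by finitely many forbidden patterns. It is \emph{effective} if it is defined by a recursively enumerable set of forbidden patterns, with positions written as words in the generators of $\Lambda$.

For a compact totally disconnected space $X$ and a group $W$, let $C(X,W)$ be the group of locally constant maps $X\to W$. For clopen $U\subseteq X$, let $w^U$ be the map equal to $w$ on $U$ and to $1$ elsewhere. Since $[v^U,w^{U'}]=[v,w]^{U\cap U'}$, we have the following.
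\begin{enumerate}
\item[$(*)$] If $W$ is perfect, then $C(X,W)$ is generated by the constants and the maps $w^U$, where $U$ runs over any generating set of the Boolean algebra of clopen sets.
\end{enumerate}

The Steinberg group $\St_d(A)$ of a unital ring $A$ has generators $x_{ij}(a)$, where $a\in A$ and $1\le i\ne j\le d$. Its defining relations are $x_{ij}(a)x_{ij}(b)=x_{ij}(a+b)$, $[x_{ij}(a),x_{jl}(b)]=x_{il}(ab)$ for $i\ne l$, and $[x_{ij}(a),x_{lm}(b)]=1$ for $j\ne l$, $i\ne m$. It maps onto the elementary matrix group $E_d(A)$. We will use the following results.

\begin{enumerate}
\item[(I)] There is an infinite graded $\FF$-algebra $R=\bigoplus_{i\ge0}R_i$, with $R_0=\FF$, given by finitely many generators of degree $1$ and finitely many homogeneous relations, such that every square matrix over $\bigoplus_{i>0}R_i$ is nilpotent \cite[Theorem 3.7]{OA1}.
\item[(II)] Let $d\ge5$. Then $\St_d(A)$ is superperfect, and $\St_d(\FF)=SL_d(\FF)$ \cite{M71}. If $A$ is finitely presented, so is $\St_d(A)$ \cite[Theorem 3]{KM99}. If $A$ is local, the kernel of $\St_d(A)\to E_d(A)$ embeds in $K_2(A)$ \cite{ST76}. If $A$ is a nonnegatively graded $\FF$-algebra with $A_0=\FF$, then $K_2(A)$ is a $2$-group \cite[Theorem 0.1]{W87}.
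\item[(III)] Over a direct product of two finitely presented non-amenable groups, every effective subshift is a continuous equivariant image of a subshift of finite type \cite[Theorem 1.2 and the remark following it]{BSS}.
\end{enumerate}

Consider the following branching property of a group $\Gamma$.
\begin{enumerate}
\item[(B)] For every nonempty finite set $\Sigma$ there are a finite set $\U$, each element $u$ of which carries a label in $\Sigma$ and an element $\bar u\in\Gamma$, and a map $\pi:\Gamma\to\U$ with this property: for all $g,g'\in\Gamma$ and $\sigma\in\Sigma$, some $u$ with label $\sigma$ satisfies $\pi(g\bar u)=\pi(g'\bar u)=u$.
\end{enumerate}
We regard $h\,\overline{\pi(h)}^{\,-1}$ as the parent of $h$. Taking $|\Sigma|=2$, we see that every element has at least two children at bounded distance. Hence (B) implies non-amenability. Clearly, (B) passes from $\Gamma$ to $\Gamma\times\Gamma$.

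\begin{lemma}
For large $d$, the group $\Gamma=\St_d(R)$ is finitely presented, periodic and superperfect, and has property $(B)$. Its quotient $\Xi=E_d(R)$ is infinite and has solvable word problem.
\end{lemma}

{\em Proof.} Some power of any element of $\Xi$ has the form $1+N$, where $N$ has entries in $\bigoplus_{i>0}R_i$. By (I), $(1+N)^{2^j}=1+N^{2^j}=1$ for large $j$. The ring $R$ is local, so (II) shows that $\Gamma$ is periodic, finitely presented and superperfect. Equality in $R$ can be decided degree by degree, which gives the claim about $\Xi$.

It suffices to prove (B) for $\Sigma=\{0,1\}$. Indeed, the case $\Sigma=\{0,1\}^j$ then follows by taking $\U^j$, assigning $\bar u_1\cdots\bar u_j$ to $(u_1,\dots,u_j)$, and tracing parents back $j$ times.

Let $M$ be the quotient of $R$ by the graded right ideal $\{y\mid yR_j=0\text{ for some }j\}$. Since $R$ is infinite and is generated by the finite set $R_1$, we have $M\ne0$, and $yR_1\ne0$ for every nonzero $y\in M$. The group $\Gamma$ acts on the right on rows in $M^d$. Let $y(g)\neq0$ be the homogeneous component of highest degree of $(1,0,\dots,0)g$.

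Let $\U$ consist of the pairs $u=(\lambda,\sigma)$, where $\sigma\in\{0,1\}$ is the label and $\lambda\in R_1^d$ is a column with one or two nonzero entries. Take $d$ so large that $2^{d-2}>2d^2|R_1|^2$. Then we can choose pairwise distinct nonempty sets $J_u\subseteq\{1,\dots,d\}$ such that $J_u$ is disjoint from the support of $\lambda$. Put
$$\bar u=\prod_{\lambda_i\ne0,\ j\in J_u}x_{ij}(\lambda_i).$$
This element adds $y\lambda$ to those coordinates of a row $y$ that lie in $J_u$. Thus, if $y(g)\lambda\ne0$, then $y(g\bar u)$ has support exactly $J_u$. Set $\pi(h)=u$ if $y(h)$ has support $J_u$, and define $\pi$ arbitrarily elsewhere.

Given $g,g'$, choose columns $\lambda,\lambda'$, each with one nonzero entry, such that $y(g)\lambda\ne0$ and $y(g')\lambda'\ne0$. One of $\lambda$, $\lambda'$, $\lambda+\lambda'$ has nonzero product with both $y(g)$ and $y(g')$. This proves (B). \qed
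\smallskip

We fix these groups $\Gamma$ and $\Xi$ for the rest of the article.

Now let $\Gamma_1,\Gamma_2$ be any groups with property (B) and with finite symmetric generating sets $\Ss_1,\Ss_2$ containing $1$. Let $k\ge2$, and let $\Phi$ be a finite set of unary function symbols that includes the identity. A \emph{cell} is a triple $z=(r,g_1,g_2)$, where $0\le r\le k+1$; its \emph{position} is $(g_1,g_2)\in\Gamma_1\times\Gamma_2$.

Apply (B) to $\Gamma_1$ with the labels $(r,s)$, where $s\in\Ss_2$. Apply it to $\Gamma_2$ with the labels $(r_j,s_j,f_j)_{j=1}^k$, where $s_j\in\Ss_1$ and $f_j\in\Phi$. In both cases $r$ and $r_j$ range over $0,\dots,k+1$. We obtain maps $\pi_i:\Gamma_i\to\U_i$. Put
$$V_i(g)=\{u\in\U_i\mid\pi_i(g\bar u)=u\},\qquad \V_i=\{V_i(g)\mid g\in\Gamma_i\}.$$
A \emph{control} is a pair of maps $v_i:\Gamma_i\to\V_i$, $i=1,2$. The \emph{standard} control is $(V_1,V_2)$. A control \emph{prescribes} the following equations in unknowns $L(z)$, the parameters being read from the label of $u$:
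\begin{align*}
L(k+1,g_1\bar u,g_2)&=L(r,g_1,g_2s), && u\in v_1(g_1),\\
L(j,g_1,g_2\bar u)&=f_j(L(r_j,g_1s_j,g_2)), && u\in v_2(g_2),\ 1\le j\le k.
\end{align*}
If $L(z')=L(z)$ is prescribed, we call $z'$ a \emph{copy} of $z$.

\begin{lemma}
{\rm(a)} Let $z$ have position $(g_1,g_2)$, and let $s\in\Ss_2$, $V\in\V_1$. There is a cell with position $(g_1\bar u,g_2s)$, $u\in V$, which is a copy of $z$ whenever $v_1(g_1)=V$.

{\rm(b)} Let $z_j$ have position $(h_j,g_2)$ and let $s_j\in\Ss_1$, $j=1,\dots,k$. For any $V,V'\in\V_2$ there is $u\in V\cap V'$ such that each $(j,h_js_j,g_2\bar u)$ is a copy of $z_j$ whenever $v_2(g_2)\in\{V,V'\}$.

{\rm(c)} Under any control, any $k$ cells have iterated copies with a common position. Also, for every cell $z$ and $f\in\Phi$, some equation $L(z')=f(L(z))$ is prescribed.

{\rm(d)} Suppose the symbols of $\Phi$ act on a set $D$ with a common fixed point. Then any choice of the values $L(0,g_1,g_2)\in D$ extends to a solution in $D$ of the equations prescribed by the standard control.
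\end{lemma}

{\em Proof.} By (B), any two members of $\V_i$ have a common element with any given label. This gives (a), (b) and the second part of (c). For the first part of (c), use (a) repeatedly to make the $\Gamma_2$-coordinates equal, and then (b) to make the $\Gamma_1$-coordinates equal.

Under the standard control, each cell with $r\ge1$ occurs on the left of exactly one equation. Pass repeatedly from the left side to the right side. If this process reaches a cell with $r=0$, it determines the value. Otherwise, assign the fixed point. This proves (d). \qed
\smallskip

Let $F=SL_5(\FF)$. Suppose that a homomorphism $F\to H$ is given, and let $e=(e_{ij})$ be the family of images of the elementary matrices. Call families $a=(a_{ij})$ and $b=(b_{ij})$ of elements of $H$, where $1\le i\ne j\le5$, \emph{compatible} if $[a_{ij},b_{lm}]=1$ whenever $j\ne l$ and $i\ne m$. Call $a$ a \emph{root family} if it is compatible with itself and with $e$, and
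$$[a_{ij},e_{jl}]=[e_{ij},a_{jl}]=a_{il}\qquad\text{for distinct }i,j,l.$$
For compatible root families put $(a+b)_{ij}=a_{ij}b_{ij}$ and $(ab)_{il}=[a_{ij},b_{jl}]$, where $j\notin\{i,l\}$. We say that $a$ and $b$ \emph{commute} if they are compatible and $ab=ba$.

\begin{lemma}
These operations are well defined. Any set of pairwise compatible root families generates an associative $\FF$-algebra $A$, with identity $e$, that consists of pairwise compatible root families. Consequently, $x_{ij}(a)\mapsto a_{ij}$ defines a homomorphism $\St_5(A)\to H$. If the given families pairwise commute, then $A$ is commutative.
\end{lemma}

{\em Proof.} Suppose that $[x,w]=1$ and that $[y,w]$ commutes with $w$ and with $[x,y]$. Then ${}^x[y,w]=[[x,y]y,w]=[y,w]\,[[x,y],w]$, whence
\begin{equation}\label{assoc}
[x,[y,w]]=[[x,y],w].
\end{equation}
Extend the given set to a maximal set $A'$ of pairwise compatible root families. Then $e\in A'$. Let $a,b\in A'$, and let $i,j,l,m$ be distinct. Applying (\ref{assoc}) to $a_{ij},e_{jl},b_{lm}$ shows that $(ab)_{im}$ does not depend on the middle index.

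As there are five indices, the middle index can always be chosen outside the indices of a given commutation relation. Hence $ab$ is compatible with every family that is compatible with $a$ and $b$. In particular, it is compatible with all members of $A'$, and therefore with itself. Applying (\ref{assoc}) to $a_{ij},b_{jl},e_{lm}$ and to $e_{ij},a_{jl},b_{lm}$ shows that $ab$ is a root family. So $ab\in A'$.

The identities $[xy,w]={}^x[y,w]\,[x,w]$ and $[x,yw]=[x,y]\,{}^y[x,w]$ show that $a+b\in A'$ and give the distributive laws. Associativity is (\ref{assoc}). Finally, $a+a=a(e+e)$ is the trivial family. \qed

\begin{lemma}
Let $\Gamma_1,\Gamma_2$ be finitely presented groups with property $(B)$. Every nonempty subshift of finite type $Y$ over $\Lambda=\Gamma_1\times\Gamma_2$ is a continuous equivariant image of a subshift $X$ such that $C(X,F)\rtimes\Lambda$ is finitely presented and the Boolean algebra of clopen subsets of $X$ is generated by finitely many $\Gamma_1$-orbits.
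\end{lemma}

{\em Proof.} Take $k=2$ and let $\Phi$ consist of the identity. Let $\mathcal A$ be the product of the alphabet of $Y$ with $\V_1\times\V_2$. Let $X$ consist of the maps $L$ from the cells to $\mathcal A$ such that
$$L(0,g_1,g_2)=(y(g_1,g_2),v_1(g_1),v_2(g_2))$$
for some $y\in Y$ and some control, and such that all equations prescribed by this control hold. Then $X$ is of finite type, and it maps onto $Y$ by Lemma 2(d).

Let $\chi_{z,a}\in\mathfrak B=C(X,\FF)$ be the characteristic function of the set $\{L(z)=a\}$. Choose a finite set $O\subset\Lambda$ so large that each defining condition of $X$, together with the control values it uses, fits in a translate of $O$. As a commutative ring, $\mathfrak B$ is defined by the relations among the $\chi_{z,a}$ with positions in a single translate of $O$. Indeed, the ring so defined is Boolean, and its homomorphisms onto $\FF$ are the points of $X$. The functor $\St_5$ respects finite products and directed unions of rings, so $\St_5(\mathfrak B)=C(X,F)$.

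Let $H$ be generated by $\Lambda\times F$ and by root families $p_{z,a}$, where $z$ has position $1$. Define the other families $p_{z,a}$ by conjugating with $\Lambda$. Impose the relations saying that the families with positions in $O$ pairwise commute and satisfy all ring relations of the corresponding $\chi_{z,a}$. Finitely many relations suffice, so $H$ is finitely presented. We will show that any two families $p=p_{z,a}$ and $p'=p_{z',a'}$ commute.

Let $q_V(g_2)$ be the family that corresponds to the set $\{v_2(g_2)=V\}$, written as a sum of families at the cell $(0,g_1,g_2)$. By the imposed relations, it does not depend on $g_1$. Hence it commutes with all families $p_{z,a}$ whose $\Gamma_2$-coordinate is $g_2$ or $g_2\bar u$, $u\in\U_2$. Define $q'_V(g_1)$ symmetrically.

First suppose that $z$ and $z'$ have the same $\Gamma_2$-coordinate $g_2$. We use induction on the distance between their $\Gamma_1$-coordinates, the case of distance $0$ being imposed. Write $q_V=q_V(g_2)$ and let $V,V'\in\V_2$. By Lemma 2(b), there are families $\wt p,\wt p\,'$ at cells with a common $\Gamma_2$-coordinate $g_2\bar u$, and with closer $\Gamma_1$-coordinates, such that
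$$pq_V=\wt p\,q_V,\qquad p'q_{V'}=\wt p\,'q_{V'}.$$
By induction, $\wt p,\wt p\,',q_V,q_{V'}$ pairwise commute. By Lemma 3, $pq_V$ commutes with $p'q_{V'}$. Thus all the families $pq_V$ and $p'q_{V'}$, where $V,V'\in\V_2$, pairwise commute. By Lemma 3 again, $p=\sum_Vpq_V$ commutes with $p'=\sum_{V'}p'q_{V'}$.

In general, we use induction on the distance between the $\Gamma_2$-coordinates. Let $g_1$ be the $\Gamma_1$-coordinate of $z$. By Lemma 2(a),
\begin{equation}\label{move}
p=\sum_{V\in\V_1}\wt p_V\,q'_V(g_1),
\end{equation}
where each $\wt p_V$ belongs to a cell whose $\Gamma_2$-coordinate is closer to that of $z'$. The family $p'$ commutes with $\wt p_V$ by induction. It commutes with $q'_V(g_1)$ by the first case, since $q'_V(g_1)$ can be written at any $\Gamma_2$-coordinate. By Lemma 3, $p'$ commutes with each summand of (\ref{move}). These summands commute with each other, so $p'$ commutes with $p$.

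Therefore the families $p_{z,a}$ generate a quotient of $\mathfrak B$. Lemma 3 gives a $\Lambda$-equivariant homomorphism $C(X,F)\to H$. The resulting map $C(X,F)\rtimes\Lambda\to H$ is inverse to the obvious map in the other direction.

Finally, formula (\ref{move}) also holds for the $\chi_{z,a}$. Iterating it shows that $\mathfrak B$ is generated by the $\chi_{z,a}$ whose $\Gamma_2$-coordinate is $1$. \qed
\smallskip

The group $F$ acts $2$-transitively on the set $\Omega$ of nonzero vectors of $\FF^5$. Let $\omega_1,\dots,\omega_5$ be the standard basis, let $F_i$ be the stabilizer of $\omega_i$, and let $A_5\le F$ be the group of even permutation matrices. The groups $F_i$ are perfect and maximal in $F$. We write $K\wr F=K^\Omega\rtimes F$ and identify $K$ with the factor at $\omega_1$.

\begin{lemma}
Let $X$ be a subshift and let $K$ be a superperfect group. Suppose that homomorphisms $C(X,F)\to H$ and $K\to H$ are given such that, in $H$,
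\begin{enumerate}
\item[(i)] $K$ centralizes $C(X,F_1)$;
\item[(ii)] $[K,{}^fK]=1$ for all $f\in F\setminus F_1$;
\item[(iii)] $y_1y_2\cdots y_5$ centralizes $C(X,A_5)$ for all $y$ in a generating set of $K$, where $y_i={}^fy$ with $f\omega_1=\omega_i$.
\end{enumerate}
Then these homomorphisms extend uniquely to a homomorphism $C(X,K\wr F)\to H$.
\end{lemma}

{\em Proof.} By (i) and (ii), we have a homomorphism from $W=K\wr F$ to $H$, and (iii) holds for all $y\in K$. The group $W$ is superperfect. Since $K$ is perfect, $W$ is generated by the subgroups ${}^yF$, $y\in K$. Hence $C(X,W)$ is generated by $C(X,F)$ and $K$, which proves uniqueness.

Let $U,U'$ be disjoint clopen sets and let $y\in K$. We claim that ${}^y(f^U)$ centralizes $C(U',F)$ for all $f\in F$. For $f\in F_1$ this follows from (i), so it suffices to consider $f=(1\,2\,3)\in A_5$. By (i), ${}^y(f^U)$ centralizes $C(U',F_1)$. The elements $y_4,y_5$ commute with $f^U$, so (iii) gives
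$${}^y(f^U)={}^{(y_2y_3)^{-1}}(f^U).$$
Hence this element also centralizes $C(U',F_2\cap F_3)$. As $F_1$ and $F_2\cap F_3$ generate $F$, the claim follows.

Let $N_U$ be the subgroup of $H$ generated by all ${}^yC(U,F)$, $y\in K$. By the claim, $[N_U,N_{U'}]=1$ for disjoint $U,U'$. For a clopen partition $U_1,\dots,U_l$ of $X$, the multiplication map $N_{U_1}\times\dots\times N_{U_l}\to H$ is therefore a homomorphism with central kernel. Its image contains the image of $W$. So $W\to H$ lifts to homomorphisms $\varphi_i:W\to N_{U_i}$. By the uniqueness of lifts for $F$, we have $\varphi_i(f)=f^{U_i}$.

Thus we obtain a homomorphism $W^l\to H$ that extends the given maps on $F^l$ and on the diagonal copy of $K$. These two subgroups generate $W^l$, so the homomorphisms for different partitions agree. \qed
\smallskip

A \emph{scheme} consists of the following data:
\begin{itemize}
\item a finite signature with one constant $c$, unary function symbols and predicates;
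\item a recursively enumerable set $T$ of universal sentences in this signature;
\item a finitely presented superperfect group $P$;
\item an integer $k\ge2$ and a finite list of pairs $(\rho,w)$, where $\rho(x_1,\dots,x_k)$ is a quantifier-free formula and $w$ is an element of the free product of $k$ copies of $P$.
\end{itemize}
For a model $D$ of $T$, let $K(D)$ be the free product of copies $P_x$, $x\in D$, of $P$, modulo the relators $w(x_1,\dots,x_k)$ for all listed pairs $(\rho,w)$ and all tuples that satisfy $\rho$. The copy of $p\in P$ in $P_x$ is denoted by $p_x$.

\begin{lemma}
Suppose that $K(D)$ is a quotient of a periodic superperfect group for every model $D$ of $T$. Let $D_0$ be a model with an element fixed by all function symbols. Then there are a finitely presented periodic group $G$ and a homomorphism $\iota:P\to G$ with the following properties.

{\rm(a)} If $p_c=1$ in every $K(D)$, then $\iota(p)$ is central in $\iota(P)$.

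{\rm(b)} If $M\subseteq P$ and $\iota(p)$ lies in the normal closure of $\iota(M)$ in $G$, then $p_c$ lies in the normal closure of $M_c$ in $K(D_0)$.
\end{lemma}

{\em Proof.} Use cells and controls over $\Delta=\Gamma\times\Gamma$, with the given $k$ and with $\Phi$ consisting of the function symbols and the identity.

Consider a control, a model $D$, and a solution $L$ in $D$ of the prescribed equations such that $L(0,g)=c$ for all $g\in\Delta$. At each position $g=(g_1,g_2)$, record $v_1(g_1)$, $v_2(g_2)$, and the truth values of all formulas
$$L(z)=L(z'),\qquad \rho(L(z_1),\dots,L(z_k))$$
whose cells have position $g$. Let $Y_0$ be the set of all records obtained in this way. A record based on a control belongs to $Y_0$ exactly when its assertions about the new constants $L(z)$ are consistent with $T$. By the completeness theorem, and since equality in $\Delta$ is recursively enumerable, $Y_0$ is an effective subshift. It is nonempty by Lemma 2(d) applied to $D_0$.

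By (III), $Y_0$ is an image of a subshift of finite type over $\Delta$. Regard the latter as a subshift over $\Lambda=\Gamma_0\times\Delta$, where $\Gamma_0$ is another copy of $\Gamma$ that acts trivially. Apply Lemma 4 to the factors $\Gamma_0$ and $\Delta$. We obtain a subshift $X$ that maps onto $Y_0$. Below, cells, controls and records always refer to $Y_0$.

Let $K$ be the free product of copies $P_z$ of $P$, indexed by the cells, and put $W=K\wr F$. The group $\Lambda$ permutes the cells through $\Delta$. It acts on $C(X,W)$ by ${}^g(w^U)=({}^gw)^{gU}$. A \emph{rule} is a pair $(U,w)$ of one of the following kinds, where $p$ runs over a finite generating set of $P$.
\begin{itemize}
\item $U$ is $\{v_i(g_i)=V\}$ and $w=p_zp_{z'}^{-1}$, where this value of the control makes $z'$ a copy of $z$.
\item $U$ is the set where $L(z)=L(z')$ is recorded as true, and $w=p_zp_{z'}^{-1}$.
\item $U$ is the set where $\rho(L(z_1),\dots,L(z_k))$ is recorded as true, and $w=w_0(z_1,\dots,z_k)$, where $(\rho,w_0)$ is a listed pair.
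\end{itemize}
The rules form finitely many $\Lambda$-orbits. Let $N$ be the quotient of $C(X,W)$ by the relators $w^U$, for all rules $(U,w)$. Put $G=N\rtimes\Lambda$ and $\iota(p)=p_{(0,1)}$.
\smallskip

\emph{Finite presentation.} Let $H$ be generated by $C(X,F)\rtimes\Lambda$ and by the groups $P_z$ with position $1$. Require that $\Gamma_0$ centralize these groups, and define the other $P_z$ by conjugating with $\Delta$. Call cells $z,z'$ \emph{independent} if $[P_z,{}^fP_{z'}]=1$ for all $f\in F\setminus F_1$. Require that any two cells with position $1$, equal or not, be independent, and that each $P_z$ with position $1$ satisfy (i) and (iii) of Lemma 5.

By Lemma 4 and $(*)$, the groups $C(X,F_1)$ and $C(X,A_5)$ are generated by finitely many $\Gamma_0$-orbits. So these requirements amount to finitely many relations. Lemma 5, applied to each $P_z$ separately, now defines elements $p_z^U$ for all clopen $U$. By uniqueness, the definition is $\Lambda$-equivariant. Impose also the relations $w^U=1$ for the rules, where $w^U$ is computed letter by letter. The resulting group $H$ is finitely presented and maps naturally onto $G$.

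We claim that all pairs of cells are independent in $H$. If $z,z'$ are independent, then Lemma 5 applied to $P_z*P_{z'}$ gives
\begin{equation}\label{indep}
[P_z^U,{}^fP_{z'}^{U'}]=1\qquad\text{for all clopen }U,U'\text{ and }f\in F\setminus F_1.
\end{equation}
Suppose first that $z,z'$ have the same second coordinate $g_2$ and different first coordinates. Put $U_V=\{v_2(g_2)=V\}$. Then $P_z\le\prod_VP_z^{U_V}$, and similarly for $z'$. For any $V,V'$, Lemma 2(b) and the rules give
$$P_z^{U_V}=P_{\wt z}^{U_V},\qquad P_{z'}^{U_{V'}}=P_{\wt z\,'}^{U_{V'}},$$
where $\wt z,\wt z\,'$ have equal second coordinates and closer first coordinates. By induction and (\ref{indep}), $z$ and $z'$ are independent. The general case follows in the same way from Lemma 2(a), by induction on the distance between the second coordinates.

Now Lemma 5 applies to all of $K$. It gives an equivariant homomorphism $C(X,W)\to H$ that kills the relators $w^U$. Hence $H\cong G$.
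\smallskip

\emph{Periodicity.} Fix $x\in X$. Let $J_x$ be the normal closure in $W$ of the elements $w$ for which there is a rule $(U,w)$ with $x\in U$. Then $W/J_x=K_x\wr F$, where $K_x$ is a quotient of $K$. Choose a model and a solution $L$ that produce the record of $x$. By Lemma 2(c), the set $D_x$ of values of $L$ is a substructure. Since $T$ is universal, $D_x$ is a model of $T$.

Any $k$ cells have iterated copies with a common position, and there all relevant truth values are recorded. Therefore the maps $P_{L(z)}\to P_z$ define an epimorphism $K(D_x)\to K_x$. So $K_x$ is a quotient of a periodic superperfect group $K'$. The group $W/[W,J_x]$ is a perfect central extension of $K_x\wr F$. Hence it is a quotient of the superperfect group $K'\wr F$, and it is periodic.

If $(U,w)$ is a rule, $U'\subseteq U$ and $a,b\in W$, then $[a,{}^bw]^{U'}=[a^{U'},{}^b(w^U)]$ is trivial in $N$. Consequently, for each $t\in[W,J_x]$, we have $t^{U'}=1$ in $N$ for all clopen subsets $U'$ of some neighborhood of $x$.

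Now let $\nu\in C(X,W)$. For every $x$, some positive power of $\nu(x)$ lies in $[W,J_x]$. By compactness, some positive power of $\nu$ is trivial in $N$. Thus $N$, and hence $G$, is periodic.
\smallskip

\emph{Properties (a) and (b).} If $p_c=1$ in every $K(D)$, then $p_{(0,1)}\in J_x$ for all $x$. So its commutator with any element of $P_{(0,1)}$ lies in every $[W,J_x]$. By the compactness argument above, this commutator is trivial in $N$. This proves (a).

For (b), take a solution $L$ in $D_0$ given by Lemma 2(d), and a point $x\in X$ that has its record. Evaluation at $x$, followed by the maps $P_z\to P_{L(z)}$, defines a homomorphism $N\to K(D_0)\wr F$. It sends every $\Lambda$-conjugate of $\iota(p)$ to $p_c$. This implies (b). \qed

\begin{lemma}
Every recursively presented periodic group $S$ is a $Q$-subgroup of a finitely generated, recursively presented, periodic, superperfect group.
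\end{lemma}

{\em Proof.} \emph{Step 1.} Let $s_1,s_2,\dots$ be the generators of $S$. By listing consequences of the relators, compute integers $n_i\ge1$ with $s_i^{n_i}=1$. Put $k_j=5n_1\cdots n_j$. Repeating every coordinate $n_{j+1}$ times embeds the permutational wreath product $S\wr A_{k_j}$ in $S\wr A_{k_{j+1}}$.

Let $W_1$ be the union of the normal closures of the groups $A_{k_j}$ in $S\wr A_{k_j}$. The $j$th normal closure contains every element with $t$ in one coordinate, $t^{-1}$ in another, and $1$ elsewhere. Since $s_j^{k_j}=1$, it contains the diagonal copy of $s_j$. Thus $S\le W_1$. The group $W_1$ is periodic and recursively presented, and it is generated by the images of a computable sequence of embeddings $\alpha_i:A_5\to W_1$.
\smallskip

\emph{Step 2.} Compute elements $\xi_i\in\Xi$ of word length $2^i$. For $a\in A_5$, define maps $\varphi_a,\psi_a:\Xi^2\to W_1$ by
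$$\varphi_a(\xi_i,1)=\psi_a(1,\xi_i)=\alpha_i(a),$$
with all other values trivial. Let $W_2$ be generated by these maps and $\Xi^2$ inside the unrestricted wreath product of $W_1$ and $\Xi^2$. It is finitely generated and perfect.

Distinct translates of the two sets $\{(\xi_i,1)\}$ and $\{(1,\xi_i)\}$ have finite computable intersections. Consider a product of translates of the maps $\varphi_a,\psi_a$. Outside a computable finite set, its nontrivial values have the form $\alpha_i(a)$, where $a$ depends only on the translate containing the point. It follows that $W_2$ is periodic and recursively presented.

The translates of $\varphi_a$ by $(\xi_i^{-1},1)$ and of $\psi_b$ by $(1,\xi_i^{-1})$ have as commutator the element $\alpha_i([a,b])$, supported at $(1,1)$. Hence $W_1\le W_2$.
\smallskip

\emph{Step 3.} Since $\Gamma$ is non-amenable, there are a finite set $E\subset\Gamma$ and a map $z:\Gamma\to E$ such that $g\mapsto gz(g)$ is exactly $2$-to-$1$ onto $\Gamma$; see \cite{BSS}. All such maps form a subshift of finite type $Z_0$. Put
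$$Z=Z_0^{\,\Xi},\qquad \Lambda'=\Bigl(\bigoplus_\Xi\Gamma\Bigr)\rtimes\Gamma,\qquad S'=C(Z,W_2)\rtimes\Lambda',$$
where the last factor of $\Lambda'$ permutes the coordinates through $\Gamma\to\Xi$. The group $\Lambda'$ is finitely generated, periodic and superperfect. It is recursively presented because equality in $\Xi$ is decidable.

The group $S'$ is periodic and contains $W_2$ as the constants. It is finitely generated by $(*)$. It is recursively presented, since the empty cylinders of $Z$ can be enumerated.

A clopen set $U\subseteq Z$ does not depend on some coordinate $\xi\in\Xi$. The sets $\{z\in U\mid z_\xi(1)=s\}$, $s\in E$, partition $U$. Their translates $\{z\in U\mid z_\xi(s^{-1})=s\}$ cover $U$ exactly twice. Hence the group of coinvariants $C(Z,\mathbb Z)_{\Lambda'}$ is zero. By the K\"unneth formula, $C(Z,W_2)$ is perfect and its second homology is $C(Z,\mathbb Z)\otimes H_2(W_2)$. The Hochschild--Serre spectral sequence now gives $H_1(S')=H_2(S')=0$.

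Finally, let $M$ be normal in $S$. Repeat the three steps for $S/M$, with the same $n_i$ and $\xi_i$. This gives a homomorphism of $S'$ whose kernel meets $S$ in $M$. \qed
\smallskip

To each vertex $v$ of a graph assign the \emph{block} $B_v=\{v\}\times\{1,\dots,6\}$. For an edge $e=vv'$, put $B_e=B_v\cup B_{v'}$. By $\Alt(Y)$ we mean the group of even finitary permutations of $Y$.

\begin{lemma}
Suppose that a homomorphism $\Alt(B_e)\to H$ is given for each edge $e$ of a tree. Assume that the images for disjoint edges commute, and that the maps for adjacent edges $e,e'$ have a common extension to $\Alt(B_e\cup B_{e'})$. Then all these maps extend to $\Alt(Y)$, where $Y$ is the union of the blocks.
\end{lemma}

{\em Proof.} It suffices to treat finite trees, and we use induction. Let the extension to $\Alt(Y)$ be constructed, and attach a new leaf $v'$ at $v$. Denote two points of $B_v$ by $1,2$. For any other point $i\in Y\cup B_{v'}$, let $t_i\in H$ be the image of $(1\,2\,i)$.

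By Carmichael's presentation of the alternating group \cite[\S6.3]{CM}, we only have to check that $(t_it_j)^2=1$ for $i\in Y\setminus\{1,2\}$ and $j\in B_{v'}$. This holds if $i\in B_v$. By assumption, $t_j$ centralizes $\Alt(B_e\setminus\{1,2\})$ for every old edge $e$. These groups generate $\Alt(Y\setminus\{1,2\})$. Conjugating by an element of the latter group, we can move $i$ into $B_v$. \qed

\section{Proofs of Theorems 1--3}

{\em Proof of Theorem 1.} The property of being a $Q$-subgroup is transitive. By Lemma 7, we may therefore assume that the given group $S$ is finitely generated and superperfect. It is a quotient of a finitely presented perfect group. Passing to the universal central extension of that group, we write $S=\wt S/J$, where $\wt S$ is finitely presented and superperfect. Since $H_2(S)=0$, we have $J=[\wt S,J]$.

Fix a finite symmetric generating set of $\wt S$ that contains $1$. Let $r_1,r_2,\dots$ be a computable list of all words in these generators that represent elements of $J$. We construct a scheme for Lemma 6.
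\smallskip

\emph{The theory.} A \emph{labelled square} is the grid graph on $\{0,\dots,l\}^2$, $l\ge2$, with its boundary edges oriented counterclockwise and labelled by generators. If the labels, starting from the lower left corner, are $a_1,\dots,a_{4l}$, then its \emph{word} is $a_{4l}\cdots a_1$. Choose computably a labelled square $\Box_j$ whose word is $r_j$ padded with $1$'s.

The signature has four functions giving the neighbors of a vertex; a function fixes the vertex if that neighbor is absent. It has predicates giving the label of the boundary edge that leaves a vertex, one more function $\nu$, and the constant $c$. The theory $T$ says the following for every $j\ge1$.
\begin{itemize}
\item At each element, the terms of length at most $j$ in the neighbor functions satisfy the same atomic formulas as at some vertex of a labelled square, or as at an isolated point.
\item The element $\nu^{j-1}(c)$ is the lower left corner of a copy of $\Box_j$.
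\end{itemize}
These are universal sentences, and they can be listed effectively. By K\"onig's lemma, each connected component of a model is a point, a square, a quarter-plane, a half-plane or a plane. In particular, its boundary is connected or empty.

Let $D_0$ be the disjoint union of the squares $\Box_j$ and one isolated point. Here $c$ is the corner of $\Box_1$, and $\nu$ takes the lower left corner of $\Box_j$ to that of $\Box_{j+1}$ and fixes all other points.
\smallskip

\emph{The relators.} Given a model $D$, add to its grid graph a vertex $o$, and join $o$ to each boundary vertex by an edge, called a \emph{spoke}. Let $P$ be the free product of $\wt S$ and three copies of the universal central extension of $A_{12}$. In $P_v$, the last three factors correspond to the edges going from $v$ to the right, upwards, and to $o$.

Identify all copies of $\wt S$. Kill the factors of absent edges and the centers of the other edge factors. Thus $K(D)$ is generated by $\wt S$ and by an image $A_e$ of $\Alt(B_e)$ for each edge $e$. Let $t_{vv'}\in A_{vv'}$ be the permutation that swaps $(v,i)$ and $(v',i)$ for all $i$. Fix $b\in B_o$, and impose the following relations.
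\begin{enumerate}
\item[(R1)] Any two edges satisfy the assumptions of Lemma 8.
\item[(R2)] The group $\wt S$ centralizes $\Alt(B_e\setminus\{b\})\le A_e$ for all $e$. Also $[\wt S,{}^g\wt S]=1$ for all $g\in\Alt(B_o)$ with $gb\ne b$.
\end{enumerate}
For $a\in\wt S$ and $y=gb\in B_o$, put $a_y={}^ga$, and let $\delta(a)=\prod_{y\in B_o}a_y$. In the next two relations, the isomorphisms are those induced by the natural bijections of blocks.
\begin{enumerate}
\item[(R3)] If $v_0,v_1,v_2,v_3$ are consecutive vertices of a unit square, then conjugation by $t_{v_2v_3}t_{v_1v_2}$ induces the isomorphism $A_{v_0v_1}\to A_{v_0v_3}$.
\item[(R4)] If a boundary edge from $v$ to $v'$ has label $a$, then conjugation by $\delta(a)t_{vv'}$ induces the isomorphism $A_{ov}\to A_{ov'}$.
\end{enumerate}
These relations are of finitely many forms. Each involves at most four groups $P_v$ and is imposed under a quantifier-free condition. So we have a scheme with $k=4$.
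\smallskip

\emph{The groups $K(D)$.} In each component of $D$ other than a point, take the spanning tree formed by one horizontal line and all vertical lines. If the component has a boundary, add one spoke; for a square, take the spoke at its lower left corner. We obtain a forest. Let $Y_i$, $i\in I$, be the unions of the blocks of its trees, with $B_o\subset Y_0$.

The stabilizer of $b$ in $\Alt(Y_0)$ is generated by the groups $\Alt(B_e\setminus\{b\})$, where $e$ runs over the edges of the corresponding tree. Hence Lemma 8, (R1) and (R2) give a homomorphism
\begin{equation}\label{onto}
\bigl(\wt S\wr_{Y_0}\Alt(Y_0)\bigr)\times\bigoplus_{i\ne0}\Alt(Y_i)\longrightarrow K(D),
\end{equation}
where the wreath product is restricted. Applying (R3) to successive unit squares, we see that for every grid edge $e$ the map $\Alt(B_e)\to A_e$ is a restriction of (\ref{onto}). Since boundaries are connected, (R4) shows that the groups of all spokes also lie in the image. So (\ref{onto}) is onto.

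Apply (R4) around the boundary of a copy of $\Box_j$, starting at its corner $v$. We find that $\delta(r_j)\theta$ centralizes $A_{ov}$, where $\theta$ is the product of the block swaps along the boundary. The permutation $\theta$ fixes $B_o\cup B_v$ pointwise, so it centralizes $A_{ov}$ as well. Therefore
$$\delta(r_j)={}^{t_{ov}}\delta(r_j).$$
The right side is a product of elements from the copies of $\wt S$ at the points of $B_v$. Hence it centralizes the copy of $\wt S$ at $b$. It follows that $r_j$ is central in the image of $\wt S$. As this holds for all $j$, the group $J=[\wt S,J]$ is trivial in $K(D)$.

Thus we may replace $\wt S$ by $S$ in (\ref{onto}). Replacing also each alternating group by its double cover, we exhibit $K(D)$ as a quotient of a periodic superperfect group. So Lemma 6 gives a finitely presented periodic group $G$ and a homomorphism $\iota:P\to G$. By Lemma 6(a), $\iota(J)=\iota([\wt S,J])=1$.
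\smallskip

\emph{The embedding.} Let $M$ be a normal subgroup of $\wt S$ that contains $J$. For $D=D_0$, consider the group $(\wt S/M)\wr_{Y_0}\Alt(Y_0)$. Map $\wt S$ onto its factor at $b$, and map the groups of grid edges in the natural way.

For a boundary vertex $v$ of $\Box_j$, let $h_v=a_i\cdots a_1$ be the product of the labels on the way from the lower left corner to $v$. It is well defined modulo $M$ because $r_j\in M$. Map $A_{ov}$ onto ${}^{\delta(h_v)}\Alt(B_o\cup B_v)$.

Relations (R3) and (R4) hold by construction. Conjugating $\Alt(B_o\cup B_v)$ by $\delta(h_v)$ has the same effect as conjugating it by the element with value $h_v^{-1}$ at all points of $B_v$. Hence any two edge groups are simultaneously conjugate to the natural ones by an element of the base group that is trivial on $B_o$. This gives (R1) and (R2).

We have obtained a homomorphism of $K(D_0)$ whose kernel on $\wt S$ is exactly $M$. By Lemma 6(b), an element $p\in\wt S$ belongs to $M$ whenever $\iota(p)$ lies in the normal closure of $\iota(M)$ in $G$. For $M=J$, this says that $\iota$ embeds $S$ in $G$. For arbitrary $M$, it says that $S$ is a $Q$-subgroup of $G$.

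The second assertion follows, since finitely generated subgroups of finitely presented groups are recursively presented. Theorem 1 is proved. \qed
\smallskip

{\em Proof of Theorem 2.} List all pairs that consist of a recursively enumerable presentation on a countable alphabet and an integer $n\ge1$. For each pair, add all $n$th powers to the relators. The restricted direct product of the resulting groups is periodic and recursively presented. Every recursively presented group of finite exponent is a direct factor of it, and hence a $Q$-subgroup. Apply Theorem 1 to this product.

The group obtained contains an infinite group $B(2,n)$, so it is not residually finite by \cite{Z91}. It also contains a finitely generated group with unsolvable word problem, because recursively presented groups of this kind exist in large odd exponent \cite{O19}. \qed
\smallskip

{\em Proof of Theorem 3.} Let $G$ be a finitely presented periodic group. For any word, we can find a trivial positive power by listing consequences of the relators. So there is a computable nondecreasing function $\beta$ such that elements of length at most $l$ have order at most $\beta(l)$. Put $N_i=1+\beta(i\,4^{i+1})$.

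In the permutational wreath product $\mathbb Z/N_i\wr A_5$, let $\alpha_{2i-1}$ be the natural embedding of $A_5$. Let $\alpha_{2i}$ be its conjugate by a generator of the first coordinate. If $a\in A_5$ moves the first point, then $\alpha_{2i}(a)\alpha_{2i-1}(a^{-1})$ has order $N_i$. Let $W_1$ be generated by the images of all $\alpha_j$ inside the restricted direct product of these wreath products.

Step 2 of the proof of Lemma 7 yields a finitely generated, recursively presented, periodic group $W_2$. The product of the translates of $\varphi_a$ by $(\xi_{2i}^{-1},1)$ and of $\varphi_{a^{-1}}$ by $(\xi_{2i-1}^{-1},1)$ has length at most $4^{i+1}$ and order at least $N_i$. An embedding of $W_2$ in $G$ would multiply lengths by at most some constant $C$. This contradicts the choice of $N_i$ for $i\ge C$.

By Theorem 1, $W_2$ lies in a finitely presented periodic group, and that group does not embed in $G$. \qed

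\begin{thebibliography}{99}

\bibitem{BSS} S. Barbieri, M. Sablik and V. Salo, {\em Self-simulable groups}, arXiv:2104.05141.

\bibitem{B72} G. Baumslag, {\em A finitely presented metabelian group with a free abelian derived group of infinite rank}, Proc. Amer. Math. Soc. {\bf 35} (1972), 61--62.

\bibitem{BS80} R. Bieri and R. Strebel, {\em Valuations and finitely presented metabelian groups}, Proc. London Math. Soc. {\bf 41} (1980), 439--464.

\bibitem{BW92} J. Block and S. Weinberger, {\em Aperiodic tilings, positive scalar curvature, and amenability of spaces}, J. Amer. Math. Soc. {\bf 5} (1992), 907--918.

\bibitem{C06} Y. de Cornulier, {\em Finitely presented wreath products and double coset decompositions}, Geom. Dedicata {\bf 122} (2006), 89--108.

\bibitem{CM} H.S.M. Coxeter and W.O.J. Moser, {\em Generators and relations for discrete groups}, 4th ed., Springer, 1980.

\bibitem{G64} E.S. Golod, {\em On nil-algebras and finitely approximable $p$-groups}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 28} (1964), 273--276.

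\bibitem{H61} G. Higman, {\em Subgroups of finitely presented groups}, Proc. Roy. Soc. Ser. A {\bf 262} (1961), 455--475.

\bibitem{I02} S.V. Ivanov, {\em Embedding free Burnside groups in finitely presented groups}, arXiv:math/0210276.

\bibitem{KM99} S. Krsti\'c and J. McCool, {\em Presenting $GL_n(k\langle T\rangle)$}, J. Pure Appl. Algebra {\bf 141} (1999), 175--183.

\bibitem{M71} J. Milnor, {\em Introduction to algebraic $K$-theory}, Princeton Univ. Press, 1971.

\bibitem{NN59} B.H. Neumann and H. Neumann, {\em Embedding theorems for groups}, J. London Math. Soc. {\bf 34} (1959), 465--479.

\bibitem{NA68} P.S. Novikov and S.I. Adian, {\em Infinite periodic groups I, II, III}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 32} (1968).

\bibitem{O19} A.Yu. Ol'shanskii, {\em Subgroups of groups finitely presented in Burnside varieties}, arXiv:1909.10113.

\bibitem{OS02} A.Yu. Ol'shanskii and M.V. Sapir, {\em Non-amenable finitely presented torsion-by-cyclic groups}, Publ. Math. IH\'ES {\bf 96} (2003), 43--169.

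\bibitem{OA1} OpenAI, {\em An infinite finitely presented periodic group}, preprint, September 23, 2026, github.com/openai/math.

\bibitem{OA2} OpenAI, {\em An infinite finitely presented residually finite $2$-group}, preprint, October 5, 2026, github.com/openai/math.

\bibitem{RTV05} L. Rowen, M. Teicher and U. Vishne, {\em Coxeter covers of the symmetric groups}, J. Group Theory {\bf 8} (2005), 139--169.

\bibitem{ST76} A.A. Suslin and M.S. Tulenbaev, {\em A theorem on stabilization for Milnor's $K_2$ functor}, Zap. Nauchn. Sem. LOMI {\bf 64} (1976), 131--152.

\bibitem{W87} C.A. Weibel, {\em Module structures on the $K$-theory of graded rings}, J. Algebra {\bf 105} (1987), 465--483.

\bibitem{Z91} E.I. Zel'manov, {\em Solution of the restricted Burnside problem for groups of odd exponent}, Math. USSR-Izv. {\bf 36} (1991), 41--60; {\em Solution of the restricted Burnside problem for $2$-groups}, Math. USSR-Sb. {\bf 72} (1992), 543--565.

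\end{thebibliography}

\end{document}
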